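\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\g{\mathfrak g}
\newcommand\n{\mathfrak n}
\newcommand\fa{\mathfrak a}
\newcommand\HH{\mathscr H}
\newcommand\UU{\mathscr U}
\newcommand\sF{\mathsf F}
\newcommand\sV{\mathsf V}
\newcommand\wt{\widetilde}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\tr{tr}
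\DeclareMathOperator\ord{ord}
\DeclareMathOperator\ad{ad}

\title[Boundedness of endomorphism rings]{On the boundedness of endomorphism rings of abelian varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this note we bound the endomorphism rings of abelian varieties over global function fields independently of their heights and conductors. We deduce uniform isogeny and Frey--Mazur theorems in positive characteristic.

Let $A$ be an abelian variety over a finite extension $K$ of $\F_p(t)$, and let $\ell\ne p$. Its \emph{monodromy algebra} is the Lie algebra of the Zariski closure of the image of $\Gal(K^{\rm sep}/K\overline\F_p)$ in $\GL(V_\ell A)$. We say that $A$ has \emph{simple monodromy} if, over $\Qbar_\ell$, this algebra acts on each irreducible constituent of $V_\ell A$ either trivially or through a simple quotient. By Proposition~\ref{p-ex}, this holds as soon as each geometrically simple factor $B$ of $A$ satisfies one of the following conditions:
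\begin{enumerate}
\item[(a)] $\dim B\le 3$;
\item[(b)] there is a place at which $B$ does not have potentially good reduction;
\item[(c)] $B$ is of $\GL_2$-type, or its monodromy algebra is $\mathfrak{sp}_{2\dim B}$.
\end{enumerate}
Discriminants of endomorphism rings are taken with respect to the form $\tr(xy\mid V_\ell A)$.

\begin{Theorem}\label{t-main}
Fix a prime $p$ and integers $g,d>0$. There is a constant $C$ such that, for every field $K$ with $[K:\F_p(t)]\le d$ and every abelian variety $A/K$ of dimension at most $g$ with simple monodromy, the prime-to-$p$ part of the discriminant of $\End(A)$ is at most $C$. In particular, the rings $\End(A)[1/p]$ fall into finitely many isomorphism classes.
\end{Theorem}

\begin{remark}
Over number fields, the corresponding finiteness is a conjecture of Coleman. R\'emond \cite{Rem} and Orr, Skorobogatov and Zarhin \cite{OSZ} showed that it implies several other uniformity conjectures, and our corollaries are deduced in the same spirit.

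Over function fields, Zarhin \cite{Zar77,Zar14} proved the Tate conjecture with finite coefficients, with constants depending on the abelian variety. For elliptic curves, Poonen \cite{Poo} bounded cyclic isogenies in terms of the gonality, and Bakker and Tsimerman \cite{BT} proved the Frey--Mazur conjecture over complex function fields. Sajadi \cite{Saj} has a Frey--Mazur theorem for semistable elliptic curves that allows positive characteristic; see also \cite{CS}. In higher dimension, Looper and Yap \cite{LY} bounded torsion uniformly in characteristic zero; see also \cite{GG}. We know of no earlier uniform bound for endomorphisms or isogenies of general abelian varieties of dimension at least two in characteristic $p$.

Several ideas below come from elsewhere. Playing an Arakelov inequality against the constraints at bad places goes back to Hindry and Silverman \cite{HS} and is the principle of \cite{LY}. For a fixed base curve, heights are bounded up to $p$-power isogeny in \cite{BST}; we need a bound linear in the genus and the conductor, and include a proof. Our auxiliary sections are of the kind used for integral points in \cite{CZ}. Ultraproducts serve, as in \cite{BHMM,HK}, to turn a sequence of counterexamples into a single variety.
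\end{remark}

For semistable $A/K$, let $h(A)$ be the degree of the Hodge bundle of its N\'eron model. Put
\[
m(A)=\max_B\ \min\{h(B')\mid B'\text{ is $K$-isogenous to }B\},
\]
where $B$ runs over the simple factors of $A$. Most of the work goes into the next statement, which needs no hypothesis on the monodromy.

\begin{Theorem}\label{t-key}
Let $\ell\neq p$ be an odd prime, $X$ a smooth geometrically connected variety over a finite field containing $\mu_\ell$, and $A\to X$ an abelian scheme with $A[\ell]$ constant. Let $K_n$ be Galois extensions of $\F_p(t)$ of degree at most $d$, and let $x_n\in X(K_n)$ be points such that each proper closed subset of $X$ contains only finitely many of them. Suppose that the fibres $A_n=A_{x_n}$ satisfy
\[
m(A_n)\to\infty\qquad\text{and}\qquad h(A_n)=O(m(A_n)).
\]
Then, for all but finitely many $n$, the monodromy algebra of $A_n$ contains a nonzero ideal of the geometric monodromy algebra of $A\to X$.
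\end{Theorem}

In the two applications that follow, $[K:\F_p(t)]\le d$, the abelian varieties $A,B$ over $K$ have dimension at most $g$ and simple monodromy, and $C$ depends only on $p,g,d$.

\begin{Corollary}[Uniform isogeny theorem]\label{c-isog}
If $A$ and $B$ are $K$-isogenous, then there is a $K$-isogeny $A\to B$ whose degree has prime-to-$p$ part at most $C$.
\end{Corollary}

\begin{Corollary}[Uniform Tate and Frey--Mazur theorems]\label{c-fm}
For every $N$ prime to $p$, the cokernel of
\[
\Hom(A,B)/N\longrightarrow\Hom_{\Gal}(A[N],B[N])
\]
is killed by $C$. For every prime $\ell>\max\{C,p\}$, the Galois module $A[\ell]$ is semisimple, and if $A[\ell]\simeq B[\ell]$, then $A$ and $B$ are $K$-isogenous.
\end{Corollary}

The products $E\times E^{(p^n)}$, with $E$ a non-isotrivial elliptic curve, show that $p$ has to be inverted. Our constants are not effective. We do not settle the case in which a simple factor of dimension at least $4$ has potentially good reduction everywhere and its monodromy splits as a nontrivial tensor product, as in Mumford's families of fourfolds.

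\section{Preliminaries}

\subsection{Definitions}
From now on $\ell\ne p$ is a fixed odd prime, and $\ell'$ denotes any prime different from $p$. Genera, degrees and numbers of places are computed on geometrically connected curves over $\overline\F_p$. Geometric monodromy algebras are semisimple, and are the derived algebras of the arithmetic ones \cite[1.3.9, 3.4.12]{Del80}. By \cite{Chin}, having simple monodromy does not depend on $\ell$. This property is preserved by products, isogenies, passage to factors and finite extensions of $K$.

Over a field finitely generated over $\F_p$, the Galois module $V_{\ell'}A$ is semisimple and $\Hom(A,B)\otimes\Z_{\ell'}=\Hom_{\Gal}(T_{\ell'}A,T_{\ell'}B)$ (Zarhin and Mori, see \cite{Zar14}). Hence, if $\mathscr Z$ is the centre of $\End(A)\otimes\Q$, then
\begin{equation}\label{e-tau}
V_{\ell'}A\otimes\Qbar_{\ell'}=\bigoplus_{\tau:\mathscr Z\to\Qbar_{\ell'}}V_\tau ,
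\end{equation}
where each $V_\tau$ is Galois isotypic, and is irreducible under the Galois group and $\End(A)$ together. If $A$ is simple, then the characteristic polynomial of a Frobenius element on $V_\tau$ is the image under $\tau$ of a polynomial over $\mathscr Z$ that is independent of $\ell'$ and $\tau$.

We say that $A/K$ has \emph{level $\ell$} if $\mu_\ell\subset K$ and $A[\ell]$ is constant. Then $A$ is semistable \cite[4.7]{SGA7} and all its endomorphisms are defined over $K$ \cite{Sil}. Its Galois group acts on $T_\ell A$ by matrices congruent to $1$ modulo $\ell$. A closed group of such matrices is torsion free and pro-$\ell$. Its Zariski closure is connected, because each element lies on an analytic one-parameter subgroup. By Zarhin's trick, $(A\times A^\vee)^4$ is principally polarized, and it has level $\ell$ if $A$ does.

Let $\pi_{\ell'}$ be the equivariant projection of $\Hom(V_{\ell'}A,V_{\ell'}B)$ onto its Galois invariants. Let $e(A,B)$ be the least positive integer such that $e(A,B)\pi_{\ell'}$ preserves $\Hom(T_{\ell'}A,T_{\ell'}B)$ for all $\ell'$, and put $e(A)=e(A,A)$.

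\begin{lemma}\label{l-e}
\begin{enumerate}
\item The number $e(A,B)=e(B,A)$ is the exponent of the prime-to-$p$ part of the discriminant group of the trace pairing $\Hom(A,B)\times\Hom(B,A)\to\Z$.
\item $e(\prod A_i)$ is the least common multiple of the $e(A_i,A_j)$.
\item If $A\to A'$ is an isogeny whose degree has prime-to-$p$ part $N$, then $e(A')$ divides $N^2e(A)$, and $e(A)$ divides $N^2e(A')$.
\item If $K'/K$ is Galois, then $e(A)$ divides $[K':K]\,e(A_{K'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace pairing is perfect on homomorphisms of Tate modules, and $\Hom(B,A)\otimes\Z_{\ell'}$ is saturated in $\Hom(T_{\ell'}B,T_{\ell'}A)$. So $\pi_{\ell'}\Hom(T_{\ell'}A,T_{\ell'}B)$ is the lattice dual to $\Hom(B,A)\otimes\Z_{\ell'}$, which gives (1). Parts (2) and (3) follow from the definition. For (4), the projection over $K$ is the projection over $K'$ followed by averaging over $\Gal(K'/K)$.
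\end{proof}

\begin{proposition}\label{p-ex}
A geometrically simple abelian variety $B/K$ satisfying {\rm(a)}, {\rm(b)} or {\rm(c)} has simple monodromy.
\end{proposition}

\begin{proof}
We may assume that $B$ has level $\ell$. Suppose that the monodromy algebra acts on an irreducible constituent $U$ of $V_\ell B\otimes\Qbar_\ell$ through $\g_1\oplus\g_2$, with both summands nonzero. Then $U=U_1\otimes U_2$ with $\dim U_i\ge2$. This already excludes (c).

The $\End(U_i)$ are lisse sheaves of weight $0$ on the curve $C^\circ$ of good reduction. For a valuation $w$ of $\Qbar$ above $p$, we measure slopes at a closed point $x$ by normalizing $w(q_x)=1$, where $q_x$ is the order of the residue field. We will use the following observation.
\begin{itemize}
\item[$(*)$] The slopes of $\End(U_i)$ cannot all vanish for every $w$ on a dense open set.
\end{itemize}
Otherwise its Frobenius eigenvalues, which are ratios of Weil numbers of bounded degree, would be roots of unity of bounded order. By Chebotarev's theorem its connected reductive monodromy group would be trivial, contradicting $\g_i\ne0$.

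Assume (a). If $\dim U=4$, then $U$ is orthogonal. It then occurs with even multiplicity in the symplectic module $V_\ell B$, which is impossible. So $\dim U=6$, and we may take $U_1$ and $U_2$ to be the standard representations of $\mathrm{SL}_2$ and $\mathrm{SO}_3$. The slopes of $B$ at $x$ are then $\frac12\pm a+jb$, with $j\in\{-1,0,1\}$ and $a,b\ge0$. If $a,b>0$, the largest slope has multiplicity one, so the Newton polygon has slopes $0,\frac12,\frac12,\frac12,\frac12,1$. This is absurd, as $\frac12+a$ is a slope different from $\frac12$ and from the largest one. Thus $ab=0$, and $b>0$ exactly when the largest slope has multiplicity $2$. The Newton polygon is independent of $w$ and constant on a dense open set. On this set, either $a$ or $b$ therefore vanishes for all $x$ and $w$, contradicting $(*)$.

Assume (b). Let $\nu$ be the logarithm of a generator of inertia at a bad place $v$. The field $\mathscr Z$ acts on the rational character group of the torus at $v$, so $\nu$ is nonzero on every $V_\tau$, and hence on $U$. We may assume that its component $\nu_1\in\g_1$ is nonzero. Fix $w$, and let $\sigma_i(x)$ be the largest slope of $\End(U_i)$ at $x$. Then $\sigma_1(x)+\sigma_2(x)\le1$. By \cite[Theorem 1.3.3]{DK}, $\sigma_i(x)$ takes its maximal value $\sigma_i$ on a dense open set. Hence $\sigma_1+\sigma_2\le1$.

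The Euler product shows that all reciprocal zeros and poles of $L(C^\circ,\End U_1,T)$ have slope at least $-\sigma_1$. The element $\nu_1$ is invariant under inertia at $v$, and the geometric Frobenius multiplies it by $q_v^{-1}$. It therefore contributes an eigenvalue of slope $-1$ and weight $-2$ to $H^1_c$. For weight reasons this eigenvalue does not cancel in the $L$-function. So $\sigma_1\ge1$ and $\sigma_2=0$. As $w$ is arbitrary and $\End(U_2)$ is self-dual, this contradicts $(*)$.
\end{proof}

\subsection{Ultraproducts}\label{s-ultra}
Fix a non-principal ultrafilter $\UU$ on $\mathbb N$. The phrase \emph{almost all $n$} refers to $\UU$, and so do limits and the symbols $O$ and $o$.

Let $K_n/\F_p(t)$ be Galois extensions of degree at most $d$, and let $K^*$ be their ultraproduct. For almost all $n$, the constant field $\F_q$ of $K_n$ and the group $\Delta=\Gal(K_n/\F_q(t))$ are independent of $n$. The group $\Delta$ acts on $K^*$, and $\F_q$ is algebraically closed in $K^*$. Let $C_n$ be the smooth projective curve of $K_n$.

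A finitely generated subfield $K_0\subset K^*$ containing $\F_q$ is the function field of a smooth geometrically connected variety $X/\F_q$. The inclusion is given by points $x_n\in X(K_n)$, defined for almost all $n$. These are \emph{generic}: each proper closed subset of $X$ misses $x_n$ for almost all $n$. Conversely, a generic sequence embeds the function field of $X$ in $K^*$. If $Z$ is a projective model of $K_0$, then $x_n$ extends to a morphism $C_n\to Z$ for almost all $n$.

After shrinking $X$, an abelian variety $A/K_0$ extends over $X$ and has fibres $A_n/K_n$. Its geometric monodromy algebra $\g$ contains the monodromy algebra $\g_n$ of $A_n$, the inclusion being defined up to conjugation by the monodromy group. Enlarging $K_0$ inside $K^*$ replaces that group by an open subgroup and does not change $\g$.

Let $M$ be the fine moduli space over $\F_q$ of principally polarized abelian varieties of a given dimension with symplectic level $\ell$ structure. The Hodge class $\lambda$ is ample on the minimal compactification $M^*$. For a point of $M(K_n)$, the degree of $\lambda$ on $C_n\to M^*$ is the height $h$ of the corresponding abelian variety \cite[V.2]{FC}.

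\begin{lemma}\label{l-big}
Suppose that $K_0$ is generated over $\F_q$ by the moduli points of $A^1,\dots,A^r$. Let $L$ be a line bundle on a projective model $Z$ of $K_0$. Then $L\cdot C_n\le c\sum_i h(A^i_n)$ for some constant $c$ and almost all $n$.
\end{lemma}

\begin{proof}
We may assume that $Z$ maps to $(M^*)^r$. This map is birational onto its image, so the sum $\lambda_Z$ of the Hodge classes is big. Some $c\lambda_Z-L$ is therefore effective, and its support does not contain the image of $C_n$ for almost all $n$.
\end{proof}

\subsection{An Arakelov inequality up to isogeny}
For semistable $B$, write $\omega_B$ for the Hodge bundle. The integer $h(B)=\deg\omega_B$ is nonnegative, and is unchanged by duality \cite[IX]{MB} and by isogenies of degree prime to $p$.

\begin{proposition}\label{p-ar}
Let $B$ be a semistable abelian variety of dimension $g$ over the function field of a curve $C$ over a finite field. Let $S$ be its set of bad places, and put $\kappa=\max\{1,2g(C)-2+|S|\}$. If $B$ has minimal height in its isogeny class, then $\mu_{\max}(\omega_B)\le 2gp^{2g}\kappa$.
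\end{proposition}

\begin{proof}
Let $\Phi$ be the absolute Frobenius. We use the contravariant logarithmic Dieudonn\'e crystal $D$ of $B$ \cite[\S4, \S5.1]{KT}. It is functorial and locally free of rank $2g$, and has maps $\sF:\Phi^*D\to D$ and $\sV:D\to\Phi^*D$ with $\sF\sV=\sV\sF=p$. Its value $\HH$ on $C$ has a connection with logarithmic poles along $S$ and contains $\omega_B$ as a subbundle. We regard $D$ as a vector bundle on a smooth lift of $(C,S)$ over the Witt vectors.

On this regular surface, the cokernel of an injection of vector bundles has projective dimension at most one. If it is killed by $p$, it is therefore a vector bundle on $C$. In particular the images of $\sF$ and $\sV$ modulo $p$ are subbundles. The image of $\sV$ is generically $\Phi^*\omega_B$, so it equals $\Phi^*\omega_B$. Thus
\begin{equation}\label{e-cok}
D/\sF\Phi^*D\simeq\Phi^*\omega_B .
\end{equation}
Both $\HH$ and $\Phi^*\HH$ are extensions built from these two images. Hence $\deg\HH=p\deg\HH$, and $\deg\HH=0$.

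If $E$ is semistable of rank at most $2g$, then all slopes of $\Phi^*E$ lie within $2g\kappa$ of $p\mu(E)$. Indeed, by Cartier descent no proper step of the Harder--Narasimhan filtration of $\Phi^*E$ is horizontal, so consecutive slopes differ by at most $\kappa$.

Suppose that two consecutive slopes $a>b$ of $\HH$ satisfy
\begin{equation}\label{e-gap}
a>p\max\{b,0\}+2g\kappa .
\end{equation}
Let $\HH_+$ be the part with slopes at least $a$. Since $a>b+\kappa$, it is horizontal. Since $pa-2g\kappa>b$, we have $\sF(\Phi^*\HH_+)\subset\HH_+$. Since $a>pb+2g\kappa$, we have $\sV(\HH_+)\subset\Phi^*\HH_+$. So over $C\setminus S$ the preimage of $\HH_+$ in $D$ is a Dieudonn\'e crystal.

On a smooth curve over a finite field, the Dieudonn\'e functor is an equivalence from $p$-divisible groups to Dieudonn\'e crystals \cite{dJ}. Hence this preimage is the crystal of a quotient $B'$ of $B$ by a subgroup scheme of $B[p]$. Let $D'$ be the logarithmic crystal of $B'$, so that $pD\subset D'\subset D$. The quotient $Q=D/D'$ is a vector bundle on $C$. It is generically $\HH/\HH_+$, so it equals $\HH/\HH_+$, and $\deg Q<0$. Filter $D/\sF\Phi^*D'$ by $D'$ and by $\sF\Phi^*D$, and compare Euler characteristics using \eqref{e-cok}. We get
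\[
\deg Q+p\,h(B')=p\,h(B)+p\deg Q .
\]
Hence $h(B')<h(B)$, a contradiction.

So \eqref{e-gap} never holds. As the smallest slope of $\HH$ is at most $0$, the largest is at most $2g\kappa(1+p+\dots+p^{2g-2})$.
\end{proof}

\begin{corollary}\label{c-ar}
Let $K/K'$ be a separable extension of global function fields with the same constant field. Let $B/K'$ be semistable of dimension at most $g$, with $\kappa$ as above. If $A$ is a quotient of $B_K$, then $m(A)\le 2g^2p^{2g}[K:K']\kappa$.
\end{corollary}

\begin{proof}
Let $B'$ have minimal height in the $K'$-isogeny class of $B$. Each simple factor of $A$ is isogenous to a quotient $Q$ of $B'_K$ by an abelian subvariety. The quotient map is smooth, so $\omega_Q$ injects into the pullback of $\omega_{B'}$. Separable pullback multiplies $\mu_{\max}$ by the degree. Now apply Proposition~\ref{p-ar}.
\end{proof}

\section{The proofs of the main results}

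\subsection{Preliminary results}

\begin{lemma}\label{l-lie}
Let $\Pi$ be a closed group of $\ell$-adic matrices congruent to $1$ modulo $\ell$, with semisimple Zariski closure $G$ and $\g=\operatorname{Lie}G$. Let $\Gamma_n\subset\Pi$ be closed subgroups whose Zariski closures have Lie algebras $\g_n$. Let $H\subset\Pi$ be the group of limits of sequences $h_n\in\Gamma_n$. Suppose that a matrix $\gamma$ normalizes $G$ without centralizing it, and that $u\gamma u^{-1}\gamma^{-1}\in H$ for all $u$ in a subset of $\Pi$ of positive Haar measure. Then some nonzero ideal $\n$ of $\g$ is contained in $\g_n$ for almost all $n$.
\end{lemma}

\begin{proof}
An analytic function on $\Pi$ that vanishes on a set of positive measure vanishes on a nonempty open set. Since $G$ is connected, such a set is Zariski dense in $G$. So the Zariski closure of $H$ contains the subgroup generated by all $u\gamma u^{-1}\gamma^{-1}$ with $u\in G$. This subgroup is connected, nontrivial and normal in $G$. Let $\n$ be its Lie algebra.

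A linear Lie algebra and its algebraic hull have the same derived algebra \cite[7.9]{Bor}. Therefore $\n=[\n,\n]$ lies in the span of $\log H$. It follows that each element of $\n$ is a limit of elements of the $\g_n$.

Write $\g=\n\oplus\n'$ as a sum of ideals. Let $(y_j)$ and $(z_j)$ be bases of $\n$ that are dual for the Killing form, and choose $y_{j,n},z_{j,n}\in\g_n$ converging to them. The operator $\Xi_n=\sum_j\ad y_{j,n}\ad z_{j,n}$ preserves $\g_n$, $\n$ and $\n'$. It tends to the identity on $\n$ and to zero on $\n'$. For almost all $n$ its characteristic polynomials on $\n$ and $\n'$ are therefore coprime. The projection $\g\to\n$ is then a polynomial in $\Xi_n$, so it preserves $\g_n$. The projections of the $y_{j,n}$ span $\n$ for almost all $n$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l-ss}
Let $B$ be an abelian variety over a global function field. Let $W\subset V_\ell B$ be a subspace which is stable under the geometric Galois group, and on which all inertia groups act unipotently. Then $W\subset V_\ell B'$ for a semistable abelian subvariety $B'\subset B$.
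\end{lemma}

\begin{proof}
The sum of all such subspaces is stable under $\End(B)$ and the full Galois group. Over $\Qbar_\ell$ it is thus the sum of those $V_\tau$ in \eqref{e-tau} on which all inertia groups act unipotently. By Grothendieck's criterion for semistability, it suffices to show that for simple $B$ this condition is independent of $\tau$.

An inertia element $\sigma$ and an endomorphism $f$ act on the special fibre of the semistable model over a finite Galois extension, and on that of the dual. Computing on their toric and abelian parts shows that $\tr(f\sigma\mid V_\ell B)$ is rational, as in \cite[4.3]{SGA7}. So there is $a\in\mathscr Z$ with $\tr(\sigma\mid V_\tau)=\tau(a)$ for all $\tau$. The eigenvalues of $\sigma$ are roots of unity. Hence $\sigma$ is unipotent on $V_\tau$ exactly when $a=\dim V_\tau$, and this does not depend on $\tau$.
\end{proof}

For the next two lemmas we keep the notation of \S\ref{s-ultra}. Let $C_n^\circ\subset C_n$ be an open curve on which $x_n$ is a morphism to $X$. Call a lisse sheaf $W$ on $X$ \emph{$n$-split} if the invariants in $W$ of the geometric fundamental group of $C_n^\circ$ form a $\pi_1(X)$-stable subspace.

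We will use the following theorem of Deligne and Drinfeld \cite{Del12,Dri}. Let $W$ be a lisse $\Qbar_\ell$-sheaf on $X$ whose Frobenius eigenvalues are algebraic numbers that are units away from $p$. For each embedding $\iota:\Qbar\to\Qbar_{\ell'}$ there is a semisimple lisse $\Qbar_{\ell'}$-sheaf $W^\iota$, its \emph{companion}, whose Frobenius eigenvalues are the images under $\iota$ of those of $W$.

\begin{lemma}\label{l-comp}
If such a $W$ is semisimple, pure of weight $0$ and $n$-split, then $W^\iota$ is $n$-split.
\end{lemma}

\begin{proof}
A pure sheaf of weight $0$ on $C_n^\circ$ is geometrically semisimple. The dimension of its geometric invariants is thus $\dim H^2_c$, which by \cite{Del80} is the number of poles of its $L$-function on $|T|=q^{-1}$. This number is the same for companions.

Write $W=W_1\oplus W_2$ on $X$, where $W_1$ is the space of geometric invariants on $C_n^\circ$. By Chebotarev's theorem, $W^\iota\simeq W_1^\iota\oplus W_2^\iota$. By the first paragraph, the geometric invariants of $W^\iota$ on $C_n^\circ$ are exactly $W_1^\iota$.
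\end{proof}

\begin{lemma}\label{l-den}
Let $A,B$ be abelian varieties of level $\ell$ over $K_0$. Suppose that, for almost all $n$, the sheaves $\Hom(V_{\ell'}A,V_{\ell'}B)$ are $n$-split for all $\ell'$ simultaneously. Then $e(A_n,B_n)$ is bounded for almost all $n$.
\end{lemma}

\begin{proof}
Put $T=\Hom(T_{\ell'}A,T_{\ell'}B)$, and let $\pi^{\rm geo}_n$ be the projection of $T\otimes\Q$ onto the geometric invariants over $K_n$. Let $\mathscr R$ be the commutant of $\pi_1(X_{\overline\F_p})$ in $\End(T)$. By hypothesis, an irreducible $\pi_1(X_{\overline\F_p})$-constituent of $T\otimes\Q$ consists either entirely of such invariants or contains none. So $\pi_n^{\rm geo}$ is a central idempotent of $\mathscr R\otimes\Q$. For each $\ell'$ there are only finitely many of these.

Cadoret, Hui and Tamagawa \cite[Theorems 1.1 and 1.3]{CHT} prove the following for a smooth proper family over $X_{\overline\F_p}$ and all large $\ell'$: the monodromy on cohomology with $\F_{\ell'}$-coefficients is semisimple, and taking monodromy invariants commutes with reduction modulo $\ell'$. Geometrically, $T$ and $\End(T)$ are direct summands of the cohomology of products of $A$, $B$ and their duals. So for large $\ell'$ the algebra $\mathscr R/\ell'$ is the commutant of a semisimple module, and is semisimple. Then $\mathscr R$ is separable over $\Z_{\ell'}$. Its centre is \'etale, and hence contains all central idempotents of $\mathscr R\otimes\Q$. We conclude that a single integer clears the denominators of $\pi_n^{\rm geo}$ for all $\ell'$ and almost all $n$.

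The Frobenius $\varphi$ of $\F_q$ acts on the geometric invariants. It is semisimple there, because $T\otimes\Q$ is a semisimple Galois module over $K_n$. The field $K_n$ has a place $v$ of degree at most $d$. The eigenvalues of a Frobenius element at $v$ on the Tate modules of $A_n$ and $B_n$ are algebraic integers of bounded degree and bounded absolute values. The eigenvalues of $\varphi^{\deg v}$ are ratios of these. So $\varphi$ is killed by a squarefree polynomial $(Y-1)R(Y)\in\Z[Y]$ which is independent of $n$ and $\ell'$. The projection onto the Galois invariants is $R(1)^{-1}R(\varphi)\pi_n^{\rm geo}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t-key}}
Since $\UU$ is arbitrary, it suffices to prove the conclusion for almost all $n$. We do this assuming only that the hypotheses hold along $\UU$. After extending the constants of $X$, we are in the situation of \S\ref{s-ultra}. Put $m_n=m(A_n)$.

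Replacing $A$ by $(A\times A^\vee)^4$ multiplies heights by $8$ and does not change $\g$, $\g_n$ or $m_n$. So we may assume that $A_n$ defines a point of $M(K_n)$. This point and its $\Delta$-conjugates define a point of $P=M^\Delta$. The corresponding map from an open subset of $C_n$ to $P$ is $\Delta$-equivariant, where $\Delta$ permutes the factors. Let $Z^\circ$ be the smooth locus of the closure of the resulting point of $P(K^*)$. It is $\Delta$-stable and geometrically irreducible, and the curves $C_n$ are generic in it. From now on varieties are taken over $\overline\F_p$.

Let $\Lambda$ be the kernel of $\Sp(T_\ell A)\to\Sp(A[\ell])$. A subscript $k$ on a group denotes its image modulo $\ell^k$. Level $\ell^k$ structures give $\Lambda_k^\Delta$-torsors $P_k\to P$, on which $\Lambda_k^\Delta\rtimes\Delta$ acts. Choose compatible components $Z^\circ_k$ of the preimages of $Z^\circ$. Choose also compatible components of the induced covers of the curves, with smooth completions $C_{n,k}$. Let
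\[
\wt\Gamma_n\subset\wt\Pi\subset\Lambda^\Delta\rtimes\Delta
\]
be the stabilizers of the towers $(C_{n,k})_k$ and $(Z_k^\circ)_k$. Both surject onto $\Delta$. Let $\Gamma_n\subset\Pi$ be the kernels.

These groups act on $\bigoplus_{\delta\in\Delta}V^\delta$, the sum of the rational Tate modules of the conjugates of $A$. The group $\wt\Gamma_n$ is the geometric monodromy group of the Weil restriction of $A_n$ to $\F_q(t)$. Let $G$ be the Zariski closure of $\Pi$. It is connected and semisimple.

Let $\Theta$ be the centralizer of $G$ in $\wt\Pi$. Since $\Pi$ is torsion free and $G$ has finite centre, $\Theta\cap\Pi=1$. So $\Theta$ maps isomorphically onto a subgroup $\Delta_0\subset\Delta$, whose preimage in $\wt\Pi$ is $\Pi\times\Theta$.

Start from a smooth projective toroidal compactification of $M$ \cite{FC}, take its product over $\Delta$, and blow up the strata in order of increasing dimension. We obtain a smooth projective $\Delta$-equivariant compactification $\overline P$ of $P$. Its boundary $D=\sum D_i$ has simple normal crossings, and each $\sigma D_i$ is either equal to $D_i$ or disjoint from it. Let $s_n$ be the number of points of $C_n$ that map to $D$. These are the points where some conjugate of $A_n$ has bad reduction. For $\sigma\in\Delta\setminus\{1\}$, let $i_v(\sigma)$ be the length at $v$ of the fixed scheme of $\sigma$ on $C_n$, and put $I_n(\sigma)=\sum_vi_v(\sigma)$.

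\begin{claim}\label{cl-count}
We have $m_n=O\big(1+s_n+\sum_{\sigma\notin\Delta_0}I_n(\sigma)\big)$.
\end{claim}

\begin{proof}
Let $K_n'=K_n^{\Delta_0}$, and let $B$ be the Weil restriction of $A_n$ to $K_n'$. Then $V_\ell B=\bigoplus_{\delta\in\Delta_0}V^\delta$, and the geometric Galois group of $K_n'$ acts through $\Pi\times\Theta$. The group $\Theta$ permutes the summands simply transitively. So its space of invariants $W$ projects isomorphically onto $V^1=V_\ell A_n$.

The geometric Galois group acts on $W$ through the projection to $\Pi$, hence by matrices congruent to $1$ modulo $\ell$. Inertia is quasi-unipotent, and so it is unipotent on $W$. By Lemma~\ref{l-ss}, $W\subset V_\ell B'$ for a semistable $B'\subset B$. The natural map $B'_{K_n}\to A_n$ is surjective, and $B'$ has at most $s_n$ bad places. By Corollary~\ref{c-ar},
\[
m_n=O\big(1+s_n+g(C_n/\Delta_0)\big).
\]
The Riemann--Hurwitz formulas for $C_n\to C_n/\Delta_0$ and $C_n\to\mathbb P^1$ give
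\[
|\Delta_0|\,\big(2g(C_n/\Delta_0)-2\big)=-2|\Delta|+\sum_{\sigma\notin\Delta_0}I_n(\sigma).\qedhere
\]
\end{proof}

Let $\overline P_k$ be the normalization of $\overline P$ in $P_k$. These covers have $\ell$-power degree. By Abhyankar's lemma, \'etale locally they are generated by monomials in $\ell$-power roots of local equations $y_i$ of the $D_i$.

\begin{claim}\label{cl-mark}
There are an ideal sheaf $\fa$ on $\overline P$ that does not vanish identically on $Z^\circ$, and compatible functions $c_k$ from the preimage of $V(\fa)$ in $\overline P_k$ to $\Lambda^\Delta_k\rtimes\Delta$. There are also sets $\Sigma_n$ of points of $C_n$ mapping to $V(\fa)$. These data have the following properties.
\begin{enumerate}
\item $c_k$ is locally constant, and $c_k(uz)=u\,c_k(z)\,u^{-1}$ for $u\in\Lambda_k^\Delta$.
\item If $v\in\Sigma_n$ and $v_k\in C_{n,k}$ are compatible points over $v$, then the $c_k(v_k)$ define an element of $\wt\Gamma_n$ that does not centralize $G$.
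\item $\sum_{v\in\Sigma_n}\ord_v\fa\ge\epsilon m_n$ for some $\epsilon>0$ and almost all $n$.
\end{enumerate}
\end{claim}

\begin{proof}
\emph{Suppose first that $\lim s_n/m_n>0$.} By Lemma~\ref{l-big}, $D\cdot C_n=O(m_n)$. So $\ord_vD$ is bounded at half of the $s_n$ boundary points at least. Hence there are a fixed nonzero vector $(a_i)$ and an $\epsilon>0$ such that
\[
\Sigma_n=\{v\mid\ord_vD_i=a_i\text{ for all }i\}
\]
has at least $\epsilon m_n$ elements for almost all $n$. Let $\fa$ be the ideal of $\bigcap_{a_i>0}D_i$.

Fix a generator of $\Z_\ell(1)$. At a point $z\in\overline P_k$ over $V(\fa)$, it gives commuting inertia generators $\gamma_i$ for the branches $D_i$. Put $c_k(z)=\prod\gamma_i^{a_i}$. Property (1) is clear from the monomial description of the cover. At $v\in\Sigma_n$, the limit of the $c_k(v_k)$ generates the inertia subgroup of $\Gamma_n$. It is nontrivial by the N\'eron--Ogg--Shafarevich criterion, and so it does not lie in $\Theta$. This proves (2), and (3) holds by construction.

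\emph{Suppose now that $s_n=o(m_n)$.} Since $m_n\to\infty$, Claim~\ref{cl-count} gives $\sigma\notin\Delta_0$ with $\lim I_n(\sigma)/m_n>0$. Let $\fa$ be the ideal of the logarithmic fixed locus of $\sigma$ (cf.\ \cite{KS}). It is the unit ideal off the fixed locus. At a fixed point, $\sigma$ preserves each $D_i$ passing through the point, and $\fa$ is generated by the functions
\[
\sigma^*f-f\quad(f\text{ regular})\qquad\text{and}\qquad\sigma^*y_i/y_i-1 .
\]
If $\fa$ vanished on $Z^\circ$, then $\sigma$ would act trivially there. It would then have a lift to $\wt\Pi$ acting trivially on all $Z_k^\circ$. Such a lift commutes with $\Pi$, contradicting $\sigma\notin\Delta_0$.

Let $z\in\overline P_k$ lie over $V(\fa)$. \'Etale locally, the units $\sigma^*y_i/y_i$ have unique $\ell$-power roots congruent to $1$ modulo $\fa$. Using these roots, $\sigma$ lifts to an automorphism of the cover near $z$. Modulo $\fa$ this lift is the identity, and it multiplies each monomial by a unit congruent to $1$. Any element of $\Lambda_k^\Delta\rtimes\Delta$ that lifts $\sigma$ and fixes $z$ differs from it by an inertia element. So our automorphism is induced by an element $c_k(z)$ of this group.

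Inertia acts faithfully on the monomials. Thus $c_k(z)$ is the unique lift $\wt\sigma$ of $\sigma$ that fixes $z$ and for which $\wt\sigma^*y/y$ has value $1$ at $z$ for every monomial $y$. The congruences above show that the same lift has this property at nearby points over $V(\fa)$. This gives (1) and the compatibility in $k$.

Let $\Sigma_n$ consist of the fixed points $v$ of $\sigma$ that either map to $P$ or have $i_v(\sigma)\ge2$. At these points, $\ord_v\fa\ge i_v(\sigma)$ and $\ord_v\fa\ge i_v(\sigma)-1$ respectively. Hence
\[
\sum_{v\in\Sigma_n}\ord_v\fa\ge\tfrac12\,(I_n(\sigma)-s_n),
\]
which proves (3).

For (2), choose a lift $\wt\sigma\in\wt\Gamma_{n,k}$ of $\sigma$ that fixes $v_k$. If $v$ maps to $P$, the cover is \'etale there and $\wt\sigma=c_k(v_k)$. Otherwise $\sigma$ acts trivially on the tangent line at $v$. Since $C_{n,k}\to C_n$ is tame, we can modify $\wt\sigma$ by inertia so that it acts trivially on the tangent line at $v_k$. Then $\wt\sigma^*y/y$ has value $1$ at $v_k$ for every nonzero rational function $y$ on $C_{n,k}$, and again $\wt\sigma=c_k(v_k)$. The limit is an element of $\wt\Gamma_n$ lifting $\sigma\notin\Delta_0$, so it does not centralize $G$.
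\end{proof}

Let $Z$ be a normal projective model of $Z^\circ$ that maps to $\overline P$ and on which $\fa$ is the ideal of a Cartier divisor. Choose a connected component $E$ of this divisor such that, after shrinking $\Sigma_n$ and $\epsilon$, all points of $\Sigma_n$ map to $E$ and
\begin{equation}\label{e-low}
\sum_{v\in\Sigma_n}\ord_vE\ge\epsilon m_n
\end{equation}
for almost all $n$. Fix one point of one such $\Sigma_n$, and let $\gamma\in\wt\Pi$ be an element attached to it by Claim~\ref{cl-mark}(2).

For each $k$, the finite group $\wt\Gamma_{n,k}$ is equal to a fixed subgroup $\wt H_k\subset\wt\Pi_k$ for almost all $n$. Put $\wt H=\varprojlim\wt H_k$. Then $H=\wt H\cap\Pi$ is the group of limits of sequences in the $\Gamma_n$.

\begin{claim}\label{cl-meas}
The set $\{u\in\Pi\mid u\gamma u^{-1}\in\wt H\}$ has positive Haar measure.
\end{claim}

\begin{proof}
Let $\theta_k$ be the proportion of the $\Pi_k$-conjugates of $\gamma$ that lie in $\wt H_k$. The measure in question is $\lim_k\theta_k$, so we must bound $\theta_k$ from below.

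Put $r=\dim Z$, and choose $L$ on $Z$ with $L$ and $L+E$ very ample. By Lemma~\ref{l-big} and the hypothesis $h(A_n)=O(m_n)$, there is an integer $b>0$ such that
\begin{equation}\label{e-up}
L\cdot C_n<b\epsilon m_n\qquad\text{for almost all }n.
\end{equation}

Let $f:Z_k\to Z$ be the normalization of $Z$ in the function field of $Z_k^\circ$. It is Galois with group $\Pi_k$, and $Z_k$ maps to $\overline P_k$. By Claim~\ref{cl-mark}(1), $f^*E$ is a disjoint union of Cartier divisors indexed by the values of $c_k$. Since $E$ is connected, these values form a single $\Pi_k$-conjugacy class, namely that of $\gamma$. Let $E'$ be the union of the divisors whose value lies in $\wt H_k$. Then
\[
\mathscr O(E')|_{E'}=f^*\mathscr O(E)|_{E'}\qquad\text{and}\qquad (f^*L)^{r-1}\cdot E'=\theta_k\deg f\,(L^{r-1}\cdot E).
\]

For $0\le j<bN$, the line bundle $(b+1)NL-(NL-jE)=(bN-j)L+j(L+E)$ is globally generated. Hence $h^0(E',f^*(NL-jE))\le h^0(E',(b+1)Nf^*L)$. Filtering by the order of vanishing along $E'$, we obtain, for fixed $k$ and $N\to\infty$,
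\begin{align*}
h^0\big(Z_k,N(f^*L-bE')\big)&\ge h^0(Z_k,Nf^*L)-bN\,h^0\big(E',(b+1)Nf^*L\big)\\
&=\frac{\deg f}{r!}\Big(L^r-\theta_k\,rb(b+1)^{r-1}(L^{r-1}\cdot E)\Big)N^r+o(N^r).
\end{align*}

Suppose that the coefficient of $N^r$ is positive. Then a multiple of $f^*L-bE'$ is linearly equivalent to an effective divisor. The image of this divisor in $Z$ is a proper closed subset, so the divisor does not contain the image of $C_{n,k}$ for almost all $n$. Thus $f^*L\cdot C_{n,k}\ge b\,E'\cdot C_{n,k}$.

For almost all $n$ we have $\wt\Gamma_{n,k}=\wt H_k$. By Claim~\ref{cl-mark}(2), every point of $C_{n,k}$ over $\Sigma_n$ then maps to $E'$. Dividing by the degree of $C_{n,k}\to C_n$ and using \eqref{e-low}, we get $L\cdot C_n\ge b\epsilon m_n$. This contradicts \eqref{e-up}. Therefore
\[
\theta_k\ge\frac{L^r}{rb(b+1)^{r-1}(L^{r-1}\cdot E)}\qquad\text{for all }k.\qedhere
\]
\end{proof}

After replacing $\gamma$ by a $\Pi$-conjugate, we may assume that $\gamma\in\wt H$. Then $u\gamma u^{-1}\gamma^{-1}\in H$ for a set of $u\in\Pi$ of positive measure. By Lemma~\ref{l-lie}, for almost all $n$ the Lie algebra of the Zariski closure of $\Gamma_n$ contains a nonzero ideal of $\operatorname{Lie}G$. This ideal acts nontrivially on some $V^\delta$. Conjugating it by a suitable element of $\wt\Gamma_n$, we may assume that $\delta=1$. Its image in $\End(V^1)$ is then a nonzero ideal of $\g$ contained in $\g_n$. This proves Theorem~\ref{t-key}.\qed

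\subsection{Proof of Theorem~\ref{t-main}}
We first show that $e(A)$ is bounded in terms of $p,g,d$. Let $r$ be the number of geometric isogeny classes of simple factors of $A$. We argue by induction on $r$, for all $g$ and $d$ at once. The case $r=0$ is trivial.

Suppose that there is a sequence $A_n/K_n$ with simple monodromy, with $r$ such classes, and with $e(A_n)\to\infty$. Replacing $t$ by a $p$-power root if necessary, we may assume that $K_n/\F_p(t)$ is separable. By Lemma~\ref{l-e}(4), after increasing $d$ we may assume that this extension is Galois and that $A_n$ has level $\ell$.

\begin{claim}
We may assume that $A_n$ is principally polarized and that $h(A_n)=O(m(A_n))$.
\end{claim}

\begin{proof}
There is an isogeny from $A_n$ to a product of simple abelian varieties, each of height at most $m(A_n)$. Factor it as an isogeny $A_n\to A_n'$ of $p$-power degree followed by one of degree prime to $p$. Then $h(A_n')\le g\,m(A_n)$ and $e(A'_n)=e(A_n)$, and $A_n'$ has level $\ell$. Replace $A_n$ by $(A_n'\times A_n'^\vee)^4$. This changes neither $r$ nor $m(A_n)$, and $e(A_n)$ still tends to infinity by Lemma~\ref{l-e}(2).
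\end{proof}

Suppose that $m(A_n)$ is bounded for almost all $n$. Then the moduli points of the $A_n$ have bounded height and bounded degree over $\F_q(t)$. By Northcott's theorem they lie in a finite set. All endomorphisms of $A_n$ are defined over $K_n$, so by Lemma~\ref{l-e}(1) the number $e(A_n)$ depends only on the moduli point. This is a contradiction. Hence $m(A_n)\to\infty$.

The moduli points define a point of $M(K^*)$. Let $K_0\subset K^*$ be the field it generates over $\F_q$, and let $A/K_0$ be the corresponding abelian variety, whose fibres are the $A_n$. Choose simple abelian subvarieties $A^i\subset A$ such that $\prod A^i\to A$ is an isogeny. This isogeny specializes to $K_n$ for almost all $n$, and its degree is fixed. By Lemma~\ref{l-e}, it suffices to bound $e(A^i_n,A^j_n)$ for each pair $i,j$ and almost all $n$.

Put $B=A^i\times A^j$. The fibres $B_n$ have simple monodromy. If $B_n$ has fewer than $r$ isogeny classes of simple factors for almost all $n$, we conclude by induction. Otherwise $m(B_n)=m(A_n)$ for almost all $n$. Apply Lemma~\ref{l-big} to the pullback of the Hodge class under the moduli map of $(B\times B^\vee)^4$. It gives
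\[
h(B_n)=O(h(A_n))=O(m(B_n)).
\]
So Theorem~\ref{t-key}, in the form proved above, applies to $B$. Write $\g$ and $\g_n$ for the monodromy algebras of $B$ and $B_n$, and $X$ for a smooth model of $K_0$ over which $B$ extends. There are only finitely many ideals in $\g$. Hence a fixed nonzero ideal $\n\subset\g$ is contained in $\g_n$ for almost all $n$.

Exchanging $i$ and $j$ if necessary, we may assume that $\n$ acts nontrivially on a summand $V_\tau$ of $V_\ell A^i\otimes\Qbar_\ell$. Put $V'=V_\ell A^j\otimes\Qbar_\ell$.

\begin{claim}\label{cl-split}
If $\n\subset\g_n$, then $\Hom(V_\tau,V')$ is $n$-split.
\end{claim}

\begin{proof}
The arithmetic monodromy group of $B$ is connected, so it normalizes $\n$. Since $V_\tau$ is isotypic, it has no nonzero $\n$-invariants. Write $V'=V'^{\,\n}\oplus V''$, where $V''$ has no nonzero $\n$-invariants, and write $\g_n=\n\oplus\n_n'$ as a sum of ideals.

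The ideal $\n$ acts nontrivially on each irreducible $\g_n$-constituent of $V_\tau\oplus V''$. Since $B_n$ has simple monodromy, $\n_n'$ acts trivially on each such constituent. Therefore
\[
\Hom(V_\tau,V')^{\g_n}=\Hom(V_\tau,V'')^{\n}=\Hom(V_\tau,V')^{\n}.
\]
The left hand side is the space of geometric invariants over $K_n$, because the geometric monodromy group of $B_n$ is connected. The right hand side is $\pi_1(X)$-stable.
\end{proof}

Since $A^i$ is simple over $K_0$, every summand $V_{\tau'}$ of $V_{\ell'}A^i\otimes\Qbar_{\ell'}$ is a companion of $V_\tau$, for every $\ell'$. The Frobenius polynomials of $A^j$ are rational. So $\Hom(V_{\tau'},V_{\ell'}A^j\otimes\Qbar_{\ell'})$ is a companion of $\Hom(V_\tau,V')$. By Claim~\ref{cl-split} and Lemma~\ref{l-comp}, $\Hom(V_{\ell'}A^i,V_{\ell'}A^j)$ is $n$-split for all $\ell'$ whenever $\n\subset\g_n$. Lemma~\ref{l-den} now bounds $e(A^i_n,A^j_n)$. This contradicts $e(A_n)\to\infty$ and completes the induction.

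The rank of $\End(A)$ is at most $4g^2$. So Lemma~\ref{l-e}(1) bounds the prime-to-$p$ part of its discriminant.

It remains to count the rings. On each simple factor of $\End(A)\otimes\Q$, our trace is a positive integral multiple of the reduced trace. Hence the discriminant for the reduced trace is also bounded away from $p$. The simple factors of $\End(A)\otimes\Q$ and their centres thus have bounded degree and are unramified outside a fixed finite set of primes. By Hermite's theorem and class field theory, there are finitely many such algebras. Each has finitely many conjugacy classes of maximal $\Z[1/p]$-orders, and $\End(A)[1/p]$ has bounded index in one of these orders. This proves Theorem~\ref{t-main}.\qed

\subsection{Proof of Corollaries~\ref{c-isog} and \ref{c-fm}}
Suppose that $A$ and $B$ are isogenous. Let $\mathscr O=\End(A\times B)[1/p]$, and let $\varepsilon\in\mathscr O$ be the projection onto $A$. By Theorem~\ref{t-main}, there are finitely many possibilities for $\mathscr O$. The conjugacy class of $\varepsilon$ under $\mathscr O^\times$ is determined by the lattices $\mathscr O\varepsilon$ and $\mathscr O(1-\varepsilon)$. By the Jordan--Zassenhaus theorem, there are thus finitely many pairs $(\mathscr O,\varepsilon)$ up to isomorphism.

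For each pair that occurs, fix $f\in(1-\varepsilon)\mathscr O\varepsilon$ and $f'\in\varepsilon\mathscr O(1-\varepsilon)$ with $f'f=N\varepsilon$ for some integer $N>0$. A $p$-power multiple of $f$ is an isogeny $A\to B$, and the prime-to-$p$ part of its degree divides $N^{2g}$. This proves Corollary~\ref{c-isog}.

Now let $A,B$ be arbitrary, and let $u:A[N]\to B[N]$ be equivariant, with $N$ prime to $p$. Let $A'$ be the quotient of $A\times B$ by the graph of $u$. It has simple monodromy, so $e=e(A')$ is bounded. Fix a prime $\ell'$ dividing $N$, and lift the $\ell'$-part of $u$ to a linear map $\tilde u:T_{\ell'}A\to T_{\ell'}B$. Then
\[
T_{\ell'}A'=(T_{\ell'}A\oplus T_{\ell'}B)+\{N^{-1}(x,\tilde ux)\mid x\in T_{\ell'}A\},
\]
and $T_{\ell'}B$ is saturated in this lattice. Choose a linear projection $\rho$ of $T_{\ell'}A'$ onto $T_{\ell'}B$.

The endomorphisms of $V_{\ell'}A'$ that have image in $V_{\ell'}B$ and are scalar on $V_{\ell'}B$ form a Galois submodule, and the scalar is an invariant functional on it. So $\pi_{\ell'}(\rho)$ is an equivariant projection onto $V_{\ell'}B$. Moreover $e\pi_{\ell'}(\rho)$ maps $T_{\ell'}A'$ into $T_{\ell'}B$. It therefore has the form $(x,y)\mapsto ey-f(x)$, with $f\in\Hom(A,B)\otimes\Z_{\ell'}$. Evaluating on $N^{-1}(x,\tilde ux)$ gives $e\tilde u\equiv f\pmod N$. Thus $eu$ comes from $\Hom(A,B)$, which proves the first assertion of Corollary~\ref{c-fm}.

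If $N=\ell'$ is a large prime and $u$ is an isomorphism, we obtain a homomorphism $A\to B$ that is bijective on $\ell'$-torsion. Such a homomorphism is an isogeny.

Finally, let $W\subset A[\ell']$ be a Galois submodule, with $\ell'$ large. By Corollary~\ref{c-isog}, there is an isogeny $A/W\to A$ of degree prime to $\ell'$. So $W$ is the kernel on $A[\ell']$ of some $f\in\End(A)$. By Theorem~\ref{t-main}, the trace form on $\End(A)/\ell'$ is nondegenerate, and hence this algebra is semisimple. Choose $f'$ in it with $ff'f=f$. Then $1-f'f$ is an equivariant projection of $A[\ell']$ onto $W$. Hence $A[\ell']$ is semisimple.\qed

\end{document}
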